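\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{\underline{Theorem}}[section]
\newtheorem{lemma}{\underline{Lemma}}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{\underline{Proposition}}[section]
\newtheorem{remark}{\underline{Remark}}[section]
\newcommand{\mv}[1]{\boldsymbol{#1}}
\newcommand{\tr}{\mathtt{tr}}
\newcommand{\diag}{\mathtt{diag}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\bar{\mathbb{E}}}

\title{MIMO Broadcasting to Three Information Receivers: The Rate-Energy Region Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A radio signal can deliver data and power at once, and the limits of doing so are described by the \emph{rate-energy} (R-E) region. Zhang and Ho found this region for a multiple-input multiple-output (MIMO) Gaussian broadcast system with one information receiver and a separate energy receiver. They asked for its extension to more receivers, with unicasting or multicasting. This paper shows that no computable extension exists once the two services are combined. With three information receivers and two messages, no algorithm can approximate the R-E region from the channel matrices. The same is true without the energy receiver, so \emph{the capacity region of the three-receiver Gaussian MIMO broadcast channel under a sum-power constraint is not computable}. Three is the smallest number of information receivers for which this can happen. With $M$ transmit antennas, the optimal weighted sum-rate cannot even be computed to within $M^{0.99}$ bits. The main step is a matching converse and coding theorem, to second order, for a family of channels with one weak receiver. The second-order term is an optimization over matrices of unbounded size, which we show to encode the halting problem by means of the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
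\end{abstract}

\section{Introduction}

Many wireless devices run on batteries that are costly or impossible to replace. An access point with several antennas can recharge some of these devices with the signal that carries data to the others. The design of such \emph{simultaneous wireless information and power transfer} (SWIPT) systems starts from one question: which combinations of data rates and delivered power are possible?

Varshney \cite{Varshney} posed this question for a single link, and Grover and Sahai \cite{Grover} treated frequency-selective channels. In \cite{ZhangHo}, Zhang and Ho introduced the multiple-input multiple-output (MIMO) broadcast model with one information decoding (ID) receiver and one energy harvesting (EH) receiver. For separated receivers, they reduced the \emph{rate-energy} (R-E) region to a convex problem in the transmit covariance. The first open problem in their list is to characterize the region for more than two receivers, with unicast or multicast information. A survey of the ensuing literature is given in \cite{Clerckx}.

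Several cases have a similar answer. When all messages are unicast, Gaussian dirty paper coding is optimal \cite{WSS}, and Luo \emph{et al.} \cite{Luo} included EH constraints for single-antenna receivers. A single multicast message leads to a convex problem \cite{Jindal}. Geng and Nair \cite{GengNair} proved that Gaussian signaling is optimal for two receivers with both private and common messages. The first remaining case has three ID receivers, two of which share a message. It is known as the compound broadcast channel \cite{WSK} or, if all receivers decode the other message, as the broadcast channel with two degraded message sets \cite{NairElGamal}. It has been solved under ordering assumptions on the receivers \cite{NairElGamal,WLSSV}. For discrete channels, Nair and Yazdanpanah \cite{NairYazdanpanah} showed that superposition coding can be suboptimal. Like their example, our channel is a product of subchannels that order the receivers in opposite ways.

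The least that one expects of a characterization is that it can be evaluated to any prescribed accuracy \cite{Korner}. This is known to be impossible for certain channels with memory \cite{Elkouss}. The exact solvability of network coding problems is also undecidable \cite{Li,Kuhne}, although this does not by itself prevent the approximation of a capacity region. We show that approximation is impossible for a memoryless Gaussian channel with one transmitter and three receivers. We are not aware of an earlier result of this kind for such channels. The main results are as follows:
\begin{itemize}
\item For three ID receivers and two messages, no algorithm approximates the R-E region, and no algorithmically generated family of outer bounds converges to it. This holds without any EH receiver. With one EH receiver, it holds even if the ID channels consist of parallel scalar subchannels.

\item For a family of channels in which one ID receiver has a small signal-to-noise ratio (SNR) $\gamma$, we determine the optimal weighted sum of rates and energy up to $o(\gamma^2)$. The converse applies to arbitrary codes and is uniform in the block length. It extracts a linear space-time map from the posterior covariance of the code.

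\item We show that optimizing over these maps is as hard as deciding whether an entangled two-player game has a perfect strategy. The latter problem is undecidable by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright, and Yuen \cite{MIP}, which we use as a black box. The channels and codes in this paper are entirely classical.
\end{itemize}

Section \ref{sec:model} gives the model and the main theorem. Section \ref{sec:weak} analyzes the channels with a weak receiver. Section \ref{sec:hard} shows that the resulting optimization problem is not computable. Section \ref{sec:conclusion} concludes the paper.

{\it Notation}: We write $\tr(\mv{S})$ and $|\mv{S}|$ for the trace and determinant, $(\cdot)^T$ and $(\cdot)^H$ for the transpose and conjugate transpose, and $\mv{S}\succeq0$ for positive semi-definiteness. A \emph{contraction} is a matrix whose singular values are at most one. All projections are orthogonal projections. The imaginary unit is $\iota$, and a complex matrix is \emph{rational} if its entries lie in $\mathbb{Q}+\iota\mathbb{Q}$. The circularly symmetric complex Gaussian (CSCG) distribution with covariance $\mv{\Sigma}$ is $\mathcal{CN}(\mv{0},\mv{\Sigma})$. Mutual information, differential entropy, and relative entropy are $I(\cdot;\cdot)$, $h(\cdot)$, and $D(\cdot\|\cdot)$. Logarithms are natural.

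\section{System Model and Problem Formulation}\label{sec:model}

A transmitter with $M$ antennas sends $\mv{x}\in\mathbb{C}^M$, and ID receiver $k$ observes
\begin{align}
\mv{y}_k=\mv{H}_k\mv{x}+\mv{z}_k,\qquad k=1,2,3,
\end{align}
where $\mv{z}_k\sim\mathcal{CN}(\mv{0},\mv{I})$ is independent over time. A separate EH receiver has channel $\mv{G}$. All channel matrices are fixed and known to every node.

There are two independent uniform messages $m_0$ and $m_1$, with rates $R_0$ and $R_1$. Message $m_1$ is multicast to receivers 1 and 2. For $m_0$ we consider two cases:
\begin{itemize}
\item {\it Unicast case}: only receiver 3 must decode $m_0$.
\item {\it Common case}: all three ID receivers must decode $m_0$.
\end{itemize}
A code of length $n$ maps $(m_0,m_1)$ to $\mv{x}(1),\ldots,\mv{x}(n)$. Its covariance is $\mv{S}=\frac1n\sum_t\E[\mv{x}(t)\mv{x}^H(t)]$. As in \cite{ZhangHo}, the power constraint is $\tr(\mv{S})\le P$ and the harvested power is $\tr(\mv{G}\mv{S}\mv{G}^H)$. The R-E region $\mathcal{C}_{\rm R-E}(P)$ is the closure of the set of triples $(R_0,R_1,Q)$ for which there are codes that meet the power constraint, deliver harvested power at least $Q$, and have vanishing average error probability. We study the problem
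\begin{align}
\mbox{(P1)}\quad R^*=\max\ \ & 2R_0+R_1+\lambda Q\nonumber\\
\mathtt{s.t.}\ \ &(R_0,R_1,Q)\in\mathcal{C}_{\rm R-E}(P),\nonumber
\end{align}
where $\lambda\ge0$. For $\lambda=0$, it asks for a weighted sum-capacity of the ordinary Gaussian broadcast channel.

An \emph{instance} of (P1) is a list of rational $\mv{H}_1,\mv{H}_2,\mv{H}_3,\mv{G},P,\lambda$. The region depends on the channels only through the Gram matrices $\mv{H}_k^H\mv{H}_k$ and $\mv{G}^H\mv{G}$. Every rational positive semi-definite matrix is the Gram matrix of a rational matrix, which can be found from its LDL factorization and the four-square theorem. We may therefore specify channels by their Gram matrices.

\begin{theorem}\label{thm:main}
In both the unicast and the common case, there is no algorithm that, given an instance of (P1) and a rational $\epsilon>0$, returns $R^*$ to within $\epsilon$. More strongly, the set of pairs consisting of an instance and a rational number $t>R^*$ is not recursively enumerable. These statements remain true for each of the following classes of instances:
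\begin{itemize}
\item[(a)] $\lambda=0$, so that the EH receiver plays no role;
\item[(b)] the three matrices $\mv{H}_k^H\mv{H}_k$ are diagonal.
\end{itemize}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:main}, which combines Sections \ref{sec:weak} and \ref{sec:hard}.
\end{IEEEproof}

\begin{corollary}\label{cor:gap}
Let $e(M)$ be any computable function with $e(M)/M\to0$. In both cases, no algorithm returns $R^*$ to within $e(M)$ for all instances. In the common case this is the right order, since $R^*$ can be computed to within $2M$ bits.
\end{corollary}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

\begin{remark}
Theorem \ref{thm:main} rules out every description of the region that can be evaluated numerically. This includes log-determinant formulas in a computable number of covariance matrices. It also shows that any list of valid outer bounds that an algorithm can generate and evaluate leaves a gap for some channel. Since proofs can be enumerated, every sound and effectively axiomatized theory fails to prove some true converse statement $R^*<t$.
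\end{remark}

\begin{remark}
The number of ID receivers cannot be reduced. For two receivers with private and common messages, the capacity region under a covariance constraint has a log-determinant description \cite{GengNair}. Any unused part of the covariance can be filled by an energy signal known to the receivers. The counterpart of (P1) then maximizes an explicit continuous function over a compact set of matrices, and a finite search approximates its value.
\end{remark}

\section{Broadcasting with One Weak Receiver}\label{sec:weak}

In this section, we construct a family of channels and solve (P1) for it to second order.

\subsection{Channel Construction}

Fix a rational matrix $\mv{A}=\diag(a_1,\ldots,a_d)$ with $\frac12\le a_i\le1$, a rational matrix $\mv{B}\in\mathbb{C}^{d\times d}$, and a small rational $\gamma>0$. Let $M=2d+1$ and write $\mv{x}=(\mv{x}_1,\mv{x}_2,x_0)$ with $\mv{x}_1,\mv{x}_2\in\mathbb{C}^d$. For $k=1,2$, define
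\begin{align}\label{eq:channel}
\mv{v}_k=\mv{x}_k+\sqrt{\gamma}\,\mv{z}_k',\quad
\mv{u}_k=\sqrt{\gamma}\,\mv{A}^{1/2}\mv{v}_k+\mv{z}_k'',\quad
y_0=x_0+z_0,\quad y_0'=x_0+z_0',
\end{align}
where all noise entries are independent $\mathcal{CN}(0,1)$. Receiver $k\in\{1,2\}$ observes $(\mv{v}_k,y_0,y_0')$, and receiver 3 observes $(\mv{u}_1,\mv{u}_2,y_0)$. Noise correlation between different receivers does not affect the R-E region. Hence (\ref{eq:channel}) is the model of Section \ref{sec:model} with
\begin{align}\label{eq:gram}
\mv{H}_1^H\mv{H}_1=\diag(\gamma^{-1}\mv{I},\mv{0},2),\quad
\mv{H}_2^H\mv{H}_2=\diag(\mv{0},\gamma^{-1}\mv{I},2),\quad
\mv{H}_3^H\mv{H}_3=\diag(\mv{\Gamma},\mv{\Gamma},1),
\end{align}
where $\mv{\Gamma}=\gamma\mv{A}(\mv{I}+\gamma^2\mv{A})^{-1}$. Set
\begin{align}
P=2d(1-\gamma)+3,\qquad R_{\rm b}=d\log(1/\gamma)+2\log4,\qquad \eta=1/\log(1/\gamma).
\end{align}
Throughout this section and its proofs, the constant $c$ and the constants in $O(\cdot)$ can be computed from $\mv{A}$ and $\mv{B}$. They do not depend on $\gamma$, the block length, or the code. We assume that $\gamma$ is below a threshold that can be computed in the same way.

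The idea of the construction is as follows. To carry $m_1$ at full rate, each of $\mv{x}_1$ and $\mv{x}_2$ must look like white Gaussian noise. The transmitter remains free to choose how these two signals depend on each other. Receiver 3 sees both, so this choice can carry a part of $m_0$. The antenna $x_0$ tells receivers 1 and 2 which choice was made.

To describe the possible dependences, let $\mathcal{M}_n$ be the set of real $2n\times2n$ matrices, viewed as the real-linear maps of $\mathbb{C}^n$. A complex number $b$ is identified with multiplication by $b$, so that $b^T=\bar b$. Define
\begin{align}
\tau(\mv{X})=\frac{\tr(\mv{X})}{2n},\quad
\langle\mv{X},\mv{Y}\rangle=\tau(\mv{X}^T\mv{Y}),\quad
\|\mv{X}\|^2=\langle\mv{X},\mv{X}\rangle,\quad
\|\mv{X}\|_1=\tau\big((\mv{X}^T\mv{X})^{1/2}\big).
\end{align}
The same factor $1/(2n)$ is used for arrays of such blocks. The \emph{scalar part} of $\mv{X}\in\mathcal{M}_n$ is the complex number $[\mv{X}]$ such that $\langle b,\mv{X}\rangle=\mathrm{Re}(\bar b[\mv{X}])$ for all $b\in\mathbb{C}$. It satisfies $|[\mv{X}]|\le\|\mv{X}\|_1\le\|\mv{X}\|$. For a $d\times d$ array $\mv{U}=(\mv{U}_{ij})$ of blocks in $\mathcal{M}_n$, let $[\mv{U}]\in\mathbb{C}^{d\times d}$ be the matrix of scalar parts. For such $\mv{U}$ and for $\mv{C}\in\mathbb{C}^{d\times d}$, put
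\begin{align}
q(\mv{U})=\sum_{i,j}a_ia_j\|\mv{U}_{ij}\|^2,\qquad
q(\mv{C})=\sum_{i,j}a_ia_j|C_{ij}|^2,\qquad
\ell(\mv{C})=\mathrm{Re}\,\tr(\mv{B}^H\mv{C}).
\end{align}
The second-order term of $R^*$ will be the value of
\begin{align}
\mbox{(P2)}\quad \Theta(\mv{A},\mv{B})=\sup_{n,\,\mv{U}}\ \ & q(\mv{U})-q([\mv{U}])+\ell([\mv{U}])\nonumber\\
\mathtt{s.t.}\ \ &\mv{U}\in\mathbb{R}^{2nd\times2nd}\mbox{ is a contraction}.\nonumber
\end{align}
Taking $\mv{U}=\mv{0}$ shows that $\Theta\ge0$. Let $\mathcal{K}$ be the closure of the set of pairs $([\mv{U}],q(\mv{U}))$, over all $n$ and all contractions. This set is compact. It is also convex, because the blockwise direct sum of two contractions averages their pairs with weights proportional to their sizes.

\subsection{Performance Outer Bound}

Consider a code of length $n$, and let the symbols in (\ref{eq:channel}) stand for the whole sequences of length $n$. Let $W$ be a random variable such that $(W,\mv{x})$ is independent of the noises $\mv{z}_k'$ and $\mv{z}_k''$. Define
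\begin{align}\label{eq:DJ}
D_k=\frac1n\E\,D\big(P_{\mv{v}_k|W}\,\|\,\mathcal{CN}(\mv{0},\mv{I})\big),\qquad D=D_1+D_2,\qquad J=\frac1nI(\mv{u}_1;\mv{u}_2|W).
\end{align}
Let $\mv{S}_{12}$ be the block of $\mv{S}$ that corresponds to $\mv{x}_1\mv{x}_2^H$. The following lemma is the core of the converse. It says that if $\mv{v}_1$ and $\mv{v}_2$ are each nearly white, then a nonlinear dependence between them is no more useful to a weak receiver than a linear one.

\begin{lemma}\label{lem:key}
For every code and every $W$ as above, $J\le c\gamma^2(1+D)+2\gamma D$. If $D\le\gamma^{3/2}$, then there is a pair $(\mv{C},\theta)\in\mathcal{K}$ such that
\begin{align}
J\le\gamma^2(\theta+c\sqrt\eta),\qquad \max_{i,j}|(\mv{S}_{12}-\mv{C})_{ij}|\le c\sqrt\eta.
\end{align}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:key}.
\end{IEEEproof}

A Taylor expansion in $\gamma$ cannot prove this lemma, since long codes have decoding thresholds at arbitrarily small SNR. The proof instead finds a larger SNR scale at which such thresholds contribute little, and transfers the bound back to $\gamma$ by a strong data processing inequality. Controlling a posterior covariance by averaging over the SNR is an idea familiar from stochastic localization \cite{ElAlaoui}.

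\begin{proposition}\label{prop:outer}
Suppose that $(R_0,R_1)$ is achieved in the unicast case by codes whose covariances converge to $\mv{S}$, where $\tr(\mv{S})\le2P$. Then
\begin{align}\label{eq:outer}
2R_0+R_1+2\gamma^2\ell(\mv{S}_{12})-\tfrac12\big(\tr(\mv{S})-P\big)\le R_{\rm b}+2\gamma^2\Theta(\mv{A},\mv{B})+c\gamma^2\sqrt\eta.
\end{align}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:outer}.
\end{IEEEproof}
A code for the common case is also a code for the unicast case, so the bound applies to both.

\subsection{Achievable Rates}

The transmitter can attain the outer bound by correlating $\mv{x}_1$ and $\mv{x}_2$ through $\mv{U}$ and then applying, across time, a unitary matrix selected by $m_0$.

\begin{proposition}\label{prop:inner}
Let $\mv{U}$ be a contraction of any size and let $2\le p_0\le4$. In the common case, rates arbitrarily close to
\begin{align}\label{eq:rates}
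R_0=\log(1+p_0)+\gamma^2\big(q(\mv{U})-q([\mv{U}])\big)+O(\gamma^3),\qquad R_1=d\log(1/\gamma)
\end{align}
are achieved by codes whose covariances converge to
\begin{align}\label{eq:S}
\mv{S}=\diag(\mv{S}',p_0),\qquad
\mv{S}'=(1-\gamma)\begin{bmatrix}\mv{I}&[\mv{U}]\\ [\mv{U}]^H&\mv{I}\end{bmatrix}.
\end{align}
The constant in $O(\gamma^3)$ does not depend on $\mv{U}$ or on its size.
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:inner}.
\end{IEEEproof}

\subsection{Performance Comparison}

It remains to give the term $\ell(\mv{S}_{12})$ an operational meaning. Let $\hat{\mv{B}}$ be the $M\times M$ Hermitian matrix with $(1,2)$ block $\mv{B}/2$, $(2,1)$ block $\mv{B}^H/2$, and zeros elsewhere. Then $\tr(\hat{\mv{B}}\mv{S})=\ell(\mv{S}_{12})$. Let $\mu$ be a rational upper bound on the largest singular value of $\hat{\mv{B}}$, computed from $\mv{B}$. We form one instance in each class of Theorem \ref{thm:main}:
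\begin{itemize}
\item[(a)] The ID channels are $\mv{H}_k\mv{T}^{-1}$ with $\mv{T}=\mv{I}-2\gamma^2\hat{\mv{B}}$, and $\lambda=0$.
\item[(b)] The ID channels are $\mv{H}_k$, the EH channel satisfies $\mv{G}^H\mv{G}=\mu\mv{I}+\hat{\mv{B}}$, and $\lambda=2\gamma^2$.
\end{itemize}
Instance (a) absorbs the energy term into the power constraint, in the same way as the optimal precoder of \cite{ZhangHo}.

\begin{theorem}\label{thm:second}
For both instances, and in both the unicast and the common case,
\begin{align}
\big|R^*-R_{\rm b}-\lambda\mu P-2\gamma^2\Theta(\mv{A},\mv{B})\big|\le\frac{c\gamma^2}{\sqrt{\log(1/\gamma)}}.
\end{align}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:second}.
\end{IEEEproof}

\section{Non-Computability of the Optimal Tradeoff}\label{sec:hard}

By Theorem \ref{thm:second}, an algorithm for (P1) yields an algorithm for (P2). In this section, we pass from (P2) to the halting problem.

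\subsection{Reduction to Orthogonal Matrices}

We first remove the concave term from (P2). Consider
\begin{align}
\mbox{(P3)}\quad \Psi(\mv{A},\mv{B})=\sup_{n,\,\mv{U}}\ \ & q(\mv{U})+\ell([\mv{U}])\nonumber\\
\mathtt{s.t.}\ \ &\mv{U}\in\mathbb{R}^{2nd\times2nd}\mbox{ is a contraction}.\nonumber
\end{align}
For any $\mv{C}\in\mathbb{C}^{d\times d}$, completing the square gives
\[
\Theta(\mv{A},\mv{B}+2\mv{A}\mv{C}\mv{A})-q(\mv{C})=\sup_{n,\,\mv{U}}\big\{q(\mv{U})+\ell([\mv{U}])-q([\mv{U}]-\mv{C})\big\}.
\]
The entries of $[\mv{U}]$ lie in the unit disc. Given $\epsilon>0$, we can therefore list a finite set $\mathcal{N}$ of rational matrices such that every contraction satisfies $q([\mv{U}]-\mv{C})\le\epsilon$ for some $\mv{C}\in\mathcal{N}$. It follows that
\begin{align}\label{eq:net}
0\le\Psi(\mv{A},\mv{B})-\max_{\mv{C}\in\mathcal{N}}\big\{\Theta(\mv{A},\mv{B}+2\mv{A}\mv{C}\mv{A})-q(\mv{C})\big\}\le\epsilon.
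\end{align}

Next, suppose that the $a_i$'s are distinct. For $\mv{B}=\mv{0}$, the maximizers of (P3) are the block-diagonal orthogonal matrices, and a small $\mv{B}$ makes their blocks interact. Given rational complex numbers $\beta_{ij}$ and $\omega_{ij}$ for $1\le i\le p<j\le2p$, consider
\begin{align}
\mbox{(P4)}\quad \Lambda=\sup_{n,\,\{\mv{V}_i\}}\ \ & \sum_{i\le p<j}\langle\mv{V}_i^T\beta_{ij},\,\omega_{ij}\mv{V}_j\rangle\nonumber\\
\mathtt{s.t.}\ \ &\mv{V}_1,\ldots,\mv{V}_{2p}\in\mathcal{M}_n\mbox{ are orthogonal}.\nonumber
\end{align}

\begin{proposition}\label{prop:perturb}
Let $d=2p$, $a_i=\frac12+\frac{i}{2d}$, $\Delta_{ij}=|a_i-a_j|$, and $0<\epsilon\le1$. For $i\le p<j$, set $B_{ij}=\epsilon\Delta_{ij}\beta_{ij}$ and $B_{ji}=-\epsilon\Delta_{ij}\bar\omega_{ij}$, and let the other entries of $\mv{B}$ be zero. Then
\begin{align}\label{eq:perturb}
\Psi(\mv{A},\mv{B})=\sum_ia_i^2+\frac{\epsilon^2}{4}\sum_{i\le p<j}\big(|\beta_{ij}|^2+|\omega_{ij}|^2\big)+\frac{\epsilon^2}{2}\Lambda+O(\epsilon^3),
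\end{align}
where the constant can be computed from the $\beta_{ij}$'s and $\omega_{ij}$'s.
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:perturb}.
\end{IEEEproof}

\subsection{Encoding of the Halting Problem}

A \emph{game} consists of a finite set $\mathcal{L}$ of labels, a partition of $\mathcal{L}$ into groups, and a set $\mathcal{F}\subseteq\mathcal{L}\times\mathcal{L}$ of forbidden pairs. A \emph{strategy} consists of an integer $n$ and projections $\mv{E}_l\in\mathbb{C}^{n\times n}$, $l\in\mathcal{L}$, that sum to $\mv{I}$ over each group. Its \emph{loss} is $\frac1n\sum_{(l,l')\in\mathcal{F}}\tr(\mv{E}_l\mv{E}_{l'})$.

\begin{theorem}[Ji \emph{et al.} \cite{MIP}]\label{thm:mip}
There is an algorithm that maps each Turing machine to a game with the following properties. If the machine halts on the empty input, some strategy has loss zero. Otherwise, every strategy has loss at least $1/2$.
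\end{theorem}

This is the synchronous form of $\mathrm{MIP}^*=\mathrm{RE}$; see also the main theorem of \cite{BCV}. The labels are question-answer pairs, grouped by question. The set $\mathcal{F}$ consists of the rejected pairs whose questions are asked together with positive probability. The loss is an upper bound on the probability of losing when the players share a maximally entangled state.

\begin{proposition}\label{prop:game}
From any game one can compute an instance of (P4) with $\Lambda\le p$ such that the following hold. If some strategy has loss zero, then $\Lambda=p$. If $\Lambda=p$, then there are strategies with arbitrarily small loss.
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:game}.
\end{IEEEproof}

The proof expresses projections through linear relations among unitary matrices, a device from the study of unitary correlations \cite{Dykema,Musat}. One further step is needed here. A transmitter may use improper signals, so the matrices in (P4) are only real-linear, and complex linearity has to be enforced.

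\section{Concluding Remarks}\label{sec:conclusion}

The R-E region of a MIMO broadcast system with separated receivers has a finite-dimensional description when there are at most two ID receivers. This paper has shown that it has no computable description when there are three and two of them share a message. The obstruction is that good codes correlate their antennas through space-time maps whose size admits no computable bound. Several questions are not settled by our argument:
\begin{itemize}
\item The number of antennas in our instances grows with the Turing machine. We do not know whether the region is computable for each fixed $M$, or for three single-antenna receivers.
\item Our proof uses a message intended for exactly two of the three receivers. It does not cover systems in which every message goes either to one receiver or to all of them.
\item Lemma \ref{lem:key} concerns only a pair of nearly Gaussian vectors, and may apply to other networks. It would be interesting to know whether the capacity region of the two-user MIMO interference channel is computable.
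\end{itemize}

\appendices

\section{Proof of Lemma \ref{lem:key}}\label{app:key}

Identify $\mathbb{C}^n$ with $\mathbb{R}^{2n}$ and multiply all signals by $\sqrt2$, so that unit CSCG noise becomes standard real Gaussian noise. Then $\mv{v}_k\in\mathbb{R}^{2nd}$ has one block per antenna, and $\mv{A}$ multiplies block $i$ by $a_i$. Let $\mv{v}=(\mv{v}_1,\mv{v}_2)$ and $\mv{K}=\E[\mv{v}\mv{v}^T]$. With this scaling, $[\mv{K}_{12}]=\mv{S}_{12}$. Put $\kappa_{ki}=\tau((\mv{K}_{kk})_{ii})$. Since the Gaussian distribution maximizes entropy, $D\ge\sum_{k,i}(\kappa_{ki}-1-\log\kappa_{ki})$. Hence
\begin{align}\label{eq:kappa}
\kappa_{ki}\le2+2D,\qquad\mbox{and}\qquad \kappa_{ki}=1+O(\sqrt D)\ \mbox{ if }D\le1.
\end{align}

For $s\ge0$, let $\mv{u}_k(s)=\sqrt s\,\mv{A}^{1/2}\mv{v}_k+\mv{z}_k''$. Define
\[
F(s,t)=\frac1nI(\mv{v};\mv{u}_1(s),\mv{u}_2(t)|W),\qquad J(s,t)=\frac1nI(\mv{u}_1(s);\mv{u}_2(t)|W).
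\]
Then $J=J(\gamma,\gamma)$ and
\begin{align}\label{eq:FJ}
F(s,t)=F(s,0)+F(0,t)-J(s,t).
\end{align}
Let $\nu_s$ be the centered Gaussian distribution with covariance $\mv{I}+s\mv{A}$, and let $D_k(s)=\frac1n\E\,D(P_{\mv{u}_k(s)|W}\|\nu_s)$. With $g(s)=\sum_i\log(1+a_is)$, writing out the relative entropy gives
\begin{align}\label{eq:marginal}
F(s,0)=g(s)-D_1(s)+\sum_i\frac{a_is\,(\kappa_{1i}-1)}{1+a_is},
\end{align}
and similarly for $F(0,t)$.

We use two known facts. In both, $\mv{z}$ is a standard Gaussian vector independent of $\mv{\xi}$.
\begin{itemize}
\item The map $\mv{\xi}\mapsto\rho\mv{\xi}+\sqrt{1-\rho^2}\,\mv{z}$ multiplies the relative entropy with respect to the standard Gaussian distribution by at most $\rho^2$, in every dimension \cite[Ch.~5]{BGL}. By data processing, this remains true if coordinate $i$ has its own coefficient $\rho_i\in[0,\rho]$.
\item Suppose that we observe $\sqrt{s_i}\,\xi_i+z_i$ for all $i$, and let $\mv{\Phi}$ be the covariance of $\mv{\xi}$ given the observation. The mutual information has first derivatives $\frac12\E[\Phi_{ii}]$ and second derivatives $-\frac12\E[\Phi_{ij}^2]$ with respect to the $s_i$'s \cite{Payaro}.
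\end{itemize}
Now let $\mv{\Phi}$ be the covariance of $\mv{v}$ given $(W,\mv{u}_1(s),\mv{u}_2(t))$, partitioned like $\mv{K}$. For a fixed code it is bounded, because $\mv{v}$ is a finitely valued vector plus Gaussian noise. We may thus average the second fact over $W$ and obtain, for $s,t>0$,
\begin{align}\label{eq:derivatives}
\partial_sF=\E\,\tau(\mv{A}\mv{\Phi}_{11}),\qquad
\partial_s^2F=-\E\,q(\mv{\Phi}_{11}),\qquad
\partial_s\partial_tF=-\E\,q(\mv{\Phi}_{12}),
\end{align}
with the corresponding formulas for $\partial_tF$ and $\partial_t^2F$.

{\it Step 1: Monotonicity.} Put $\sigma(s)=s/(1+s)$. For $s\le s'$, we can generate $\mv{u}_1(s)$ by scaling $\mv{u}_1(s')$ and adding independent noise. After standardizing $\nu_s$ and $\nu_{s'}$, this is the map in the first fact, with
\[
\rho_i^2=\frac{s(1+a_is')}{s'(1+a_is)}\le\frac{\sigma(s)}{\sigma(s')}.
\]
The same fact, applied to the map from $\mv{v}_k$ to $\mv{u}_k(s)$, gives
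\begin{align}\label{eq:Dk}
D_k(s)\le\sigma(s)D_k.
\end{align}
Note that $J(s,t)+D_1(s)=\frac1n\E\,D(P_{\mv{u}_1(s)|W,\mv{u}_2(t)}\|\nu_s)$. Applying the first fact conditionally on $(W,\mv{u}_2(t))$, we get
\[
J(s,t)\le\frac{\sigma(s)}{\sigma(s')}\big(J(s',t)+\sigma(s')D_1\big).
\]
The same holds in the second argument. Since $\sigma(\gamma)\ge\gamma/2$, the function $f(s,t)=J(s,t)/(\sigma(s)\sigma(t))$ satisfies
\begin{align}\label{eq:monotone}
f(s,t)\le f(s',t')+2D/\gamma,\qquad \gamma\le s\le s',\quad\gamma\le t\le t'.
\end{align}
Moreover, $f(1,1)\le4F(1,0)\le4\sum_i\kappa_{1i}\le c(1+D)$. As $J\le\gamma^2f(\gamma,\gamma)$, the first claim of the lemma follows.

{\it Step 2: Choice of a scale.} From now on, assume $D\le\gamma^{3/2}$. The error in (\ref{eq:monotone}) is then at most $2\sqrt\gamma$, and $0\le f\le c$ on $[\gamma,1]^2$. Let $r_l=4^l\sqrt\gamma$ for $0\le l\le L$, where $L$ is the largest integer with $r_L\le\gamma^{1/4}$. Then $1/L=O(\eta)$. The $L$ increments $f(r_{l+1},r_{l+1})-f(r_l,r_l)$ sum to at most $c$, so one of them is at most $c/L$. Let $r=r_l$ for this increment, and let $f_*=f(r,r)$. By (\ref{eq:monotone}),
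\begin{align}\label{eq:Jf}
J\le\gamma^2(f_*+2\sqrt\gamma),
\end{align}
and $f=f_*+O(\eta)$ on the square $[r,4r]^2$.

Since $r=O(\eta)$, it follows that $J(s,t)=f_*st+O(\eta r^2)$ on this square. For $s\in[r,4r]$, (\ref{eq:kappa}), (\ref{eq:marginal}), and (\ref{eq:Dk}) give $F(s,0)=g(s)+O(r\gamma^{3/4})$. This error is $O(\eta r^2)$, because $r\ge\sqrt\gamma$. Thus, by (\ref{eq:FJ}),
\begin{align}\label{eq:Fapprox}
F(s,t)=g(s)+g(t)-f_*st+O(\eta r^2),\qquad(s,t)\in[r,4r]^2.
\end{align}

{\it Step 3: The posterior covariance.} Fix a smooth probability density with compact support in $(1,4)^2$, and draw $(s/r,t/r)$ from it. Let $\bE$ denote the expectation over $(s,t)$ and all other randomness. By integration by parts, each derivative of order $j\le2$ of the error term in (\ref{eq:Fapprox}) has average $O(\eta r^{2-j})$. We also have $g'=\sum_ia_i+O(r)$ and $g''=-\sum_ia_i^2+O(r)$. Hence (\ref{eq:derivatives}) yields, for $k=1,2$,
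\begin{align}\label{eq:moments}
\bE\,\tau(\mv{A}\mv{\Phi}_{kk})=\sum_ia_i+O(\eta),\quad
\bE\,q(\mv{\Phi}_{kk})=\sum_ia_i^2+O(\eta),\quad
\bE\,q(\mv{\Phi}_{12})=f_*+O(\eta).
\end{align}

The matrix $\mv{K}-\bE\mv{\Phi}$ is the second moment of the posterior mean, so it is positive semi-definite. By (\ref{eq:kappa}), the first part of (\ref{eq:moments}), and $a_i\ge\frac12$, we have $\tau(\mv{K}-\bE\mv{\Phi})=O(\eta)$. Every block of this matrix is therefore $O(\eta)$ in the norm $\|\cdot\|_1$. In particular,
\begin{align}\label{eq:means}
\bE\,\tau((\mv{\Phi}_{kk})_{ii})=1+O(\eta),\qquad \bE\,[\mv{\Phi}_{12}]=\mv{S}_{12}+O(\eta).
\end{align}
Combining (\ref{eq:moments}) and (\ref{eq:means}), we obtain
\begin{align}\label{eq:white}
\tfrac14\bE\|\mv{\Phi}_{kk}-\mv{I}\|^2\le\bE\,q(\mv{\Phi}_{kk}-\mv{I})
=\bE\,q(\mv{\Phi}_{kk})-2\sum_ia_i^2\,\bE\,\tau((\mv{\Phi}_{kk})_{ii})+\sum_ia_i^2=O(\eta).
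\end{align}

{\it Step 4: The contraction.} Since $\mv{\Phi}\succeq0$, we have $\mv{\Phi}_{12}=\mv{\Phi}_{11}^{1/2}\mv{U}\mv{\Phi}_{22}^{1/2}$ for a contraction $\mv{U}$, which can be chosen measurably by using pseudo-inverses. Put $\mv{N}_k=\mv{\Phi}_{kk}^{1/2}-\mv{I}$. Then
\[
\mv{\Phi}_{12}-\mv{U}=\mv{N}_1\mv{U}+\mv{U}\mv{N}_2+\mv{N}_1\mv{U}\mv{N}_2.
\]
For $x\ge0$, both $(\sqrt x-1)^2$ and $(\sqrt x-1)^4$ are at most $(x-1)^2$. H\"older's inequality for Schatten norms thus gives
\[
\|\mv{\Phi}_{12}-\mv{U}\|\le2\|\mv{\Phi}_{11}-\mv{I}\|+2\|\mv{\Phi}_{22}-\mv{I}\|,
\]
and $\bE\|\mv{\Phi}_{12}-\mv{U}\|^2=O(\eta)$ by (\ref{eq:white}).

Let $\mv{C}=\bE\,[\mv{U}]$ and $\theta=\bE\,q(\mv{U})\le d$. Then $(\mv{C},\theta)\in\mathcal{K}$, since $\mathcal{K}$ is compact and convex. By (\ref{eq:means}), $\mv{C}=\mv{S}_{12}+O(\sqrt\eta)$. By (\ref{eq:moments}) and the triangle inequality for the norm $(\bE\,q(\cdot))^{1/2}$, we have $f_*=\theta+O(\sqrt\eta)$. Together with (\ref{eq:Jf}), this proves the lemma.

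\section{Proof of Proposition \ref{prop:outer}}\label{app:outer}

Consider one code of length $n$ in the sequence, and let $\mv{S}$ denote its covariance. Let $p_0,p_1,p_2$ be the average powers of $x_0,\mv{x}_1,\mv{x}_2$. Take $W=(m_0,y_0)$ in (\ref{eq:DJ}). By Fano's inequality and the independence of the messages, for $k=1,2$,
\begin{align*}
nR_0-o(n)&\le I(m_0;y_0,\mv{u}_1,\mv{u}_2)\le I(m_0;y_0)+I(W;\mv{u}_1,\mv{u}_2),\\
nR_1-o(n)&\le I(\mv{x};y_0,\mv{v}_k,y_0'|m_0)\le2I(\mv{x};y_0|m_0)+I(\mv{x};\mv{v}_k|W).
\end{align*}
The last step uses the chain rule and $h(y_0'|W,\mv{v}_k)\le h(y_0'|m_0)=h(y_0|m_0)$. Adding twice the first bound to the average of the second over $k$, we get
\begin{align}\label{eq:fano}
n(2R_0+R_1)-o(n)\le2I(\mv{x};y_0)+\frac12\sum_{k=1}^2I(\mv{x};\mv{v}_k|W)+2I(W;\mv{u}_1,\mv{u}_2).
\end{align}

For the first two terms, the concavity of the logarithm and the definition of $D_k$ give
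\begin{align*}
\tfrac1nI(\mv{x};y_0)&\le\log(1+p_0)\le\log4+\tfrac14(p_0-3),\\
\tfrac1nI(\mv{x};\mv{v}_k|W)&=d\log(1/\gamma)+p_k-d(1-\gamma)-D_k.
\end{align*}

For the third term, let $\mv{\Sigma}$ be the time-averaged complex second-moment matrix of $(\mv{u}_1,\mv{u}_2)$. Its blocks satisfy $\mv{\Sigma}_{12}=\gamma\mv{A}^{1/2}\mv{S}_{12}\mv{A}^{1/2}$ and $\mv{\Sigma}_{kk}=\mv{I}+O(\gamma)$. Put $\mv{\Xi}=\mv{\Sigma}_{11}^{-1/2}\mv{\Sigma}_{12}\mv{\Sigma}_{22}^{-1/2}$. Then
\begin{align*}
\tfrac1nh(\mv{u}_1,\mv{u}_2)&\le\sum_k\log|\pi e\mv{\Sigma}_{kk}|+\log|\mv{I}-\mv{\Xi}\mv{\Xi}^H|\\
&\le\sum_k\log|\pi e\mv{\Sigma}_{kk}|-\gamma^2q(\mv{S}_{12})+O(\gamma^3).
\end{align*}
The entropy of $\mathcal{CN}(\mv{0},\mv{\Sigma}_{kk})$ is at most its cross-entropy relative to $\mathcal{CN}(\mv{0},\mv{I}+\gamma\mv{A})$, and this cross-entropy depends only on second moments. Hence, by (\ref{eq:Dk}),
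\[
\log|\pi e\mv{\Sigma}_{kk}|-\tfrac1nh(\mv{u}_k|W)\le D_k(\gamma)\le\gamma D_k.
\]
Since $h(\mv{u}_1,\mv{u}_2|W)=h(\mv{u}_1|W)+h(\mv{u}_2|W)-nJ$, it follows that
\[
\tfrac1nI(W;\mv{u}_1,\mv{u}_2)\le\gamma D+J-\gamma^2q(\mv{S}_{12})+O(\gamma^3).
\]

Substituting into (\ref{eq:fano}), we find that the left side of (\ref{eq:outer}) is at most
\begin{align}\label{eq:almost}
R_{\rm b}-\big(\tfrac12-2\gamma\big)D+2J+2\gamma^2\big(\ell(\mv{S}_{12})-q(\mv{S}_{12})\big)+O(\gamma^3),
\end{align}
up to a term that vanishes as $n\to\infty$.

If $D>\gamma^{3/2}$, the first part of Lemma \ref{lem:key} bounds (\ref{eq:almost}) by $R_{\rm b}-D/4+O(\gamma^2)\le R_{\rm b}$. This suffices because $\Theta\ge0$. If $D\le\gamma^{3/2}$, the second part bounds it by
\[
R_{\rm b}+2\gamma^2\big(\theta-q(\mv{C})+\ell(\mv{C})\big)+O(\gamma^2\sqrt\eta)
\]
for some $(\mv{C},\theta)\in\mathcal{K}$, and $\theta-q(\mv{C})+\ell(\mv{C})\le\Theta$. Letting $n\to\infty$ proves the proposition.

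\section{Proof of Proposition \ref{prop:inner}}\label{app:inner}

We use superposition coding \cite[Chs.~5 and 8]{ElGamalKim} on blocks of $N$ channel uses. For any joint distribution of an auxiliary variable $W$ and an input block $\mv{x}$ with finite second moments, it achieves in the common case all rates with
\begin{align}\label{eq:superposition}
NR_0<I(W;\mv{y}_3),\quad NR_1<I(\mv{x};\mv{y}_k|W),\quad N(R_0+R_1)<I(\mv{x};\mv{y}_k),\qquad k=1,2.
\end{align}
By the law of large numbers, the codes can be chosen so that their covariances converge to that of the input distribution.

Let $\mv{U}$ have blocks in $\mathcal{M}_n$. Over $n$ channel uses, let $(\mv{x}_1,\mv{x}_2)$ be a centered real Gaussian vector with covariance
\[
\frac{1-\gamma}{2}\begin{bmatrix}\mv{I}&\mv{U}\\ \mv{U}^T&\mv{I}\end{bmatrix}.
\]
Its time-averaged complex covariance is $\mv{S}'$. Place $L$ independent copies side by side to form $\mv{X}'\in\mathbb{C}^{2d\times N}$, where $N=nL\ge2d$. The first $2d$ antennas send $\mv{X}=\mv{X}'\mv{\Omega}$, where $\mv{\Omega}$ is an independent Haar-distributed $N\times N$ unitary matrix. The last antenna sends independent $\mathcal{CN}(0,p_0)$ symbols $x_0$. Let $W=(\mv{\Omega},x_0)$.

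Given $W$, each of $\mv{x}_1$ and $\mv{x}_2$ has independent $\mathcal{CN}(0,1-\gamma)$ entries. Hence, for $k=1,2$,
\begin{align}\label{eq:strong}
\tfrac1NI(\mv{x};\mv{y}_k|W)=d\log(1/\gamma),\qquad\tfrac1NI(\mv{x};\mv{y}_k)=d\log(1/\gamma)+\log(1+2p_0).
\end{align}
For receiver 3, we have $I(W;\mv{y}_3)=N\log(1+p_0)+h(\mv{u}_1,\mv{u}_2)-h(\mv{u}_1,\mv{u}_2|\mv{\Omega})$. Put $h_0=2\log|\pi e(\mv{I}+\gamma\mv{A})|$ and $\tilde{\mv{A}}=\gamma(1-\gamma)\mv{A}(\mv{I}+\gamma\mv{A})^{-1}$. The noise is invariant under $\mv{\Omega}$, so
\begin{align}\label{eq:conditional}
\tfrac1Nh(\mv{u}_1,\mv{u}_2|\mv{\Omega})=h_0+\frac1{2n}\log\big|\mv{I}-\tilde{\mv{A}}^{1/2}\mv{U}\tilde{\mv{A}}\mv{U}^T\tilde{\mv{A}}^{1/2}\big|=h_0-\gamma^2q(\mv{U})+O(\gamma^3).
\end{align}
The error is uniform in $\mv{U}$, because the $2nd$ singular values of $\tilde{\mv{A}}^{1/2}\mv{U}\tilde{\mv{A}}^{1/2}$ are all at most $\gamma$.

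To find $h(\mv{u}_1,\mv{u}_2)$, we compare $\mv{X}$ with a matrix $\mv{X}_*$ whose columns are independent $\mathcal{CN}(\mv{0},\mv{S}')$ vectors. Both distributions are invariant under right multiplication by unitary matrices. We can therefore couple them as $\mv{X}=\mv{Y}^{1/2}\mv{\Omega}_0$ and $\mv{X}_*=\mv{Y}_*^{1/2}\mv{\Omega}_0$. Here $\mv{Y}=\mv{X}\mv{X}^H$, $\mv{Y}_*=\mv{X}_*\mv{X}_*^H$, and $\mv{\Omega}_0$ is a uniformly distributed $2d\times N$ matrix with orthonormal rows, independent of $(\mv{Y},\mv{Y}_*)$.

By the Powers--St{\o}rmer inequality \cite{Powers}, the squared Frobenius norm of $\mv{Y}^{1/2}-\mv{Y}_*^{1/2}$ is at most the trace norm of $\mv{Y}-\mv{Y}_*$. As $L\to\infty$, both $\mv{Y}/N$ and $\mv{Y}_*/N$ converge in mean to $\mv{S}'$. Thus the mean squared distance between $\mv{X}$ and $\mv{X}_*$ is $o(N)$. By the convexity of relative entropy and the formula for two Gaussian distributions with equal covariance, the relative entropy between the two resulting distributions of $(\mv{u}_1,\mv{u}_2)$ is also $o(N)$.

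These two distributions have the same time-averaged second moments, and the second is CSCG with independent, identically distributed columns. Their relative entropy therefore equals the difference of their entropies. Hence
\begin{align}\label{eq:unconditional}
\lim_{L\to\infty}\tfrac1Nh(\mv{u}_1,\mv{u}_2)=h_0+\log\big|\mv{I}-\tilde{\mv{A}}^{1/2}[\mv{U}]\tilde{\mv{A}}[\mv{U}]^H\tilde{\mv{A}}^{1/2}\big|=h_0-\gamma^2q([\mv{U}])+O(\gamma^3).
\end{align}
By (\ref{eq:conditional}) and (\ref{eq:unconditional}), $\frac1NI(W;\mv{y}_3)$ tends to the rate $R_0$ in (\ref{eq:rates}). For small $\gamma$, this rate is below $\log(1+2p_0)$. In view of (\ref{eq:strong}), the sum-rate constraint in (\ref{eq:superposition}) is then inactive, and the proposition follows.

\section{Proof of Theorem \ref{thm:second}}\label{app:second}

In the converse parts, we pass to a subsequence of codes whose covariances converge.

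For instance (b), we have $\tr(\mv{S})\le P$ and $Q\le\mu P+\ell(\mv{S}_{12})$, so Proposition \ref{prop:outer} gives the upper bound on $R^*$. For the lower bound, apply Proposition \ref{prop:inner} and let $p_0$ increase to 3. In the limit, $\tr(\mv{S})=P$ and $Q=\mu P+(1-\gamma)\ell([\mv{U}])$. Thus
\begin{align}\label{eq:lower}
R^*\ge R_{\rm b}+\lambda\mu P+2\gamma^2\big(q(\mv{U})-q([\mv{U}])+\ell([\mv{U}])\big)-c\gamma^3,
\end{align}
and we take the supremum over $\mv{U}$.

Instance (a) is equivalent to the channel (\ref{eq:gram}) under the constraint $\tr(\mv{T}^2\mv{S})\le P$. For small $\gamma$, this constraint implies $\tr(\mv{S})\le2P$, and for all $\mv{S}\succeq0$ with $\tr(\mv{S})\le2P$ we have
\[
\tr(\mv{T}^2\mv{S})=\tr(\mv{S})-4\gamma^2\ell(\mv{S}_{12})+O(\gamma^4).
\]
Hence the left side of (\ref{eq:outer}) is at least $2R_0+R_1-c\gamma^4$, which gives the upper bound. For the lower bound, take $p_0=3+4\gamma^2\ell([\mv{U}])-c\gamma^3$ in Proposition \ref{prop:inner}. If $c$ is large enough, the covariance (\ref{eq:S}) meets the constraint strictly. Since $2\log(1+p_0)=2\log4+2\gamma^2\ell([\mv{U}])+O(\gamma^3)$, we again obtain (\ref{eq:lower}).

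\section{Proof of Proposition \ref{prop:perturb}}\label{app:perturb}

Set $\beta_{ij}=\omega_{ij}=0$ for the remaining pairs $i<j$. For orthogonal $\mv{V}_1,\ldots,\mv{V}_d\in\mathcal{M}_n$, write $\mv{Y}_{ij}=\beta_{ij}+\mv{V}_i\omega_{ij}\mv{V}_j$. Then
\[
\|\mv{Y}_{ij}\|^2=|\beta_{ij}|^2+|\omega_{ij}|^2+2\langle\mv{V}_i^T\beta_{ij},\omega_{ij}\mv{V}_j\rangle.
\]
So (\ref{eq:perturb}) states that $\Psi=\sum_ia_i^2+\frac{\epsilon^2}4\sup\sum_{i<j}\|\mv{Y}_{ij}\|^2+O(\epsilon^3)$. All constants below are independent of $n$ and $\epsilon$.

For a contraction $\mv{U}$, the numbers $r_i=1-\sum_j\|\mv{U}_{ij}\|^2$ and $r_i'=1-\sum_j\|\mv{U}_{ji}\|^2$ are nonnegative. From $2a_ia_j=a_i^2+a_j^2-\Delta_{ij}^2$, we get
\begin{align}\label{eq:deficit}
\delta:=\sum_ia_i^2-q(\mv{U})=\frac12\sum_ia_i^2(r_i+r_i')+\frac12\sum_{i\ne j}\Delta_{ij}^2\|\mv{U}_{ij}\|^2.
\end{align}
By the definition of $\mv{B}$,
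\begin{align}\label{eq:linear}
\ell([\mv{U}])=\epsilon\sum_{i<j}\Delta_{ij}\big(\langle\beta_{ij},\mv{U}_{ij}\rangle-\langle\omega_{ij},\mv{U}_{ji}^T\rangle\big).
\end{align}

First, we prove the upper bound. Since $\mv{U}=\mv{I}$ attains the value $\sum_ia_i^2$, we may assume $\delta\le\ell([\mv{U}])$. By (\ref{eq:deficit}) and (\ref{eq:linear}), $\ell([\mv{U}])=O(\epsilon\sqrt\delta)$, so $\delta=O(\epsilon^2)$. Thus $r_i=O(\epsilon^2)$, and $\|\mv{U}_{ij}\|=O(\epsilon)$ for $i\ne j$. Let $\mv{V}_i$ be an orthogonal polar factor of $\mv{U}_{ii}$. The singular values of $\mv{U}_{ii}$ lie in $[0,1]$, so
\[
\|\mv{U}_{ii}-\mv{V}_i\|_1\le1-\|\mv{U}_{ii}\|^2=O(\epsilon^2).
\]
The matrix $\mv{I}-\mv{U}\mv{U}^T$ is positive semi-definite, and $\tau(\mv{I}-\mv{U}\mv{U}^T)=\sum_ir_i=O(\epsilon^2)$. For $i<j$, its $(i,j)$ block therefore gives $\|\sum_l\mv{U}_{il}\mv{U}_{jl}^T\|_1=O(\epsilon^2)$. The terms with $l\ne i,j$ are $O(\epsilon^2)$ in this norm by the Cauchy--Schwarz inequality. Since every block of $\mv{U}$ is a contraction, we conclude that $\|\mv{V}_i\mv{U}_{ji}^T+\mv{U}_{ij}\mv{V}_j^T\|_1=O(\epsilon^2)$. In other words, $\mv{U}_{ij}'=-\mv{V}_i\mv{U}_{ji}^T\mv{V}_j$ satisfies
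\[
\|\mv{U}_{ij}-\mv{U}_{ij}'\|_1=O(\epsilon^2),\qquad\|\mv{U}_{ij}'\|=\|\mv{U}_{ji}\|.
\]
The bracket in (\ref{eq:linear}) equals
\[
\langle\beta_{ij},\mv{U}_{ij}\rangle+\langle\mv{V}_i\omega_{ij}\mv{V}_j,\mv{U}_{ij}'\rangle=\tfrac12\langle\mv{Y}_{ij},\mv{U}_{ij}+\mv{U}_{ij}'\rangle+O(\epsilon^2).
\]
For every $\mv{X}$, we have $\epsilon\Delta_{ij}\langle\mv{Y}_{ij},\mv{X}\rangle-\Delta_{ij}^2\|\mv{X}\|^2\le\epsilon^2\|\mv{Y}_{ij}\|^2/4$. Average this inequality over $\mv{X}=\mv{U}_{ij}$ and $\mv{X}=\mv{U}_{ij}'$, and sum over $i<j$. With (\ref{eq:deficit}), this gives
\[
\ell([\mv{U}])-\delta\le\frac{\epsilon^2}4\sum_{i<j}\|\mv{Y}_{ij}\|^2+O(\epsilon^3).
\]

Next, we prove the lower bound. Given orthogonal $\mv{V}_i$'s, let $\mv{V}=\diag(\mv{V}_1,\ldots,\mv{V}_d)$. Define $\mv{N}$ by $\mv{N}_{ii}=\mv{0}$ and, for $i<j$,
\[
\mv{N}_{ij}=\frac{\mv{Y}_{ij}}{2\Delta_{ij}},\qquad\mv{N}_{ji}=-\mv{V}_j\mv{N}_{ij}^T\mv{V}_i.
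\]
Then $\mv{N}\mv{V}^T$ is skew-symmetric and has operator norm $O(1)$. Hence $\mv{U}=\exp(\epsilon\mv{N}\mv{V}^T)\mv{V}$ is orthogonal and equals $\mv{V}+\epsilon\mv{N}+O(\epsilon^2)$ in operator norm. For this $\mv{U}$, we have $r_i=r_i'=0$. Equations (\ref{eq:deficit}) and (\ref{eq:linear}) become
\[
\delta=\frac{\epsilon^2}4\sum_{i<j}\|\mv{Y}_{ij}\|^2+O(\epsilon^3),\qquad
\ell([\mv{U}])=\frac{\epsilon^2}2\sum_{i<j}\|\mv{Y}_{ij}\|^2+O(\epsilon^3),
\]
and their difference matches the upper bound.

\section{Proof of Proposition \ref{prop:game}}\label{app:game}

Projections that sum to $\mv{I}$ are mutually orthogonal. We may thus add to $\mathcal{F}$ all pairs of distinct labels from the same group without changing any loss.

{\it Construction.} Consider the complex vectors $(z_0,(z_l)_{l\in\mathcal{L}})$ such that the $z_l$'s of each group sum to $z_0$. On this space, take the linear forms
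\begin{align}\label{eq:forms}
z_0;\qquad z_0-2z_l\ \mbox{ and }\ z_0+(\iota-1)z_l\quad(l\in\mathcal{L});\qquad z_0-2z_l-2z_{l'}\quad((l,l')\in\mathcal{F}).
\end{align}
Let $m$ be the number of these forms, and let $\mathcal{V}\subseteq\mathbb{C}^m$ be the subspace of their joint values. The projection $\mv{\Pi}$ onto $\mathcal{V}$ is a rational matrix that can be computed. Put $p=2m$ and\[
\mv{\Pi}_+=\mv{\Pi}\otimes\frac12\begin{bmatrix}1&1\\1&1\end{bmatrix},\qquad
\mv{\Pi}_-=\bar{\mv{\Pi}}\otimes\frac12\begin{bmatrix}1&1\\1&-1\end{bmatrix},
\]
where the bar denotes entrywise conjugation. Then $\mv{\Pi}_+$ is the projection onto the vectors that consist of two equal copies of an element of $\mathcal{V}$, and $\mv{\Pi}_-$ has operator norm $1/\sqrt2$. Identify each of the two index ranges in (P4) with $\{1,\ldots,m\}\times\{0,1\}$. For $i=(\alpha,s)$ and $j=(\alpha',s')$, set
\[
\omega_{ij}=\iota^{ss'},\qquad\beta_{ij}=\tfrac12\bar\Pi_{\alpha\alpha'}\,\omega_{ij}.
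\]
Then $\bar\beta_{ij}\omega_{ij}=(\mv{\Pi}_+)_{ij}$ and $\beta_{ij}\omega_{ij}=(\mv{\Pi}_-)_{ij}$.

Every $\mv{X}\in\mathcal{M}_n$ is the orthogonal sum of a complex-linear part $\mv{X}^+=(\mv{X}-\iota\mv{X}\iota)/2$ and an antilinear part $\mv{X}^-=(\mv{X}+\iota\mv{X}\iota)/2$. For $b\in\mathbb{C}$, we have $\mv{X}b=b\mv{X}^++\bar b\mv{X}^-$. Let $\mv{W}=(\mv{V}_i^T)_{i\le p}$ and $\mv{V}=(\mv{V}_j)_{j>p}$, viewed as columns of blocks. Both have squared norm $p$. The objective of (P4) equals $\langle\mv{W}^+,\mv{\Pi}_+\mv{V}^+\rangle+\langle\mv{W}^-,\mv{\Pi}_-\mv{V}^-\rangle$. By the Cauchy--Schwarz inequality, it is at most
\begin{align}\label{eq:cs}
\sqrt p\,\Big(\|\mv{\Pi}_+\mv{V}^+\|^2+\tfrac12\|\mv{V}^-\|^2\Big)^{1/2}
=\sqrt p\,\Big(p-\|(\mv{I}-\mv{\Pi}_+)\mv{V}^+\|^2-\tfrac12\|\mv{V}^-\|^2\Big)^{1/2}.
\end{align}
In particular, $\Lambda\le p$.

{\it From a strategy to $\Lambda=p$.} If $\{\mv{E}_l\}$ has loss zero, then $\mv{E}_l\mv{E}_{l'}=\mv{0}$ for all $(l,l')\in\mathcal{F}$, so each such $\mv{E}_l+\mv{E}_{l'}$ is a projection. Substituting $z_0=\mv{I}$ and $z_l=\mv{E}_l$ in (\ref{eq:forms}) then gives $m$ unitary matrices. Let $\mv{W}=\mv{V}$ consist of two copies of this list. Since $\mv{\Pi}_+\mv{V}=\mv{V}$, the objective equals $p$.

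{\it From $\Lambda=p$ to strategies.} Take a sequence of feasible points, of arbitrary sizes, along which the objective tends to $p$. Write $\mv{X}\approx\mv{Y}$ if $\|\mv{X}-\mv{Y}\|\to0$ along this sequence. By (\ref{eq:cs}), $\mv{V}^-\approx\mv{0}$ and $\mv{V}^+\approx\mv{\Pi}_+\mv{V}^+$. Each $\mv{V}_j^+$ is a complex contraction with $\|\mv{V}_j^+\|\to1$, so it is close to its unitary polar factor. Hence there are complex matrices $\mv{Z}_0$ and $\mv{Z}_l$, with the $\mv{Z}_l$'s of each group summing to $\mv{Z}_0$, such that every form in (\ref{eq:forms}) evaluated at them is $\approx$ a unitary matrix. Multiplying all of them on the left by one unitary matrix, we may assume $\mv{Z}_0\approx\mv{I}$.

Since $\mv{I}-2\mv{Z}_l$ is close to a unitary matrix, $\mv{Z}_l\approx\mv{Z}_l'$ for a normal matrix $\mv{Z}_l'$ whose eigenvalues lie on the circle $|1-2z|=1$. The normal matrix $\mv{I}+(\iota-1)\mv{Z}_l'$ is also close to a unitary matrix, so its singular values $|1+(\iota-1)z|$ tend to one in mean square. The circles $|1-2z|=1$ and $|1+(\iota-1)z|=1$ meet only at $0$ and $1$. By compactness, the eigenvalues of $\mv{Z}_l'$ approach $\{0,1\}$ in mean square. Rounding them gives projections $\mv{F}_l\approx\mv{Z}_l$.

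For $(l,l')\in\mathcal{F}$, the last form in (\ref{eq:forms}) gives
\[
1+8\|\mv{F}_l\mv{F}_{l'}\|^2=\|\mv{I}-2\mv{F}_l-2\mv{F}_{l'}\|^2\to1,
\]
so $\mv{F}_l\mv{F}_{l'}\approx\mv{0}$.

It remains to make each group sum exactly to $\mv{I}$. Number the labels of a group as $1,\ldots,r$, and let $\mv{N}=\sum_ll\mv{F}_l$. Assign each eigenvalue of $\mv{N}$ to a nearest element of $\{1,\ldots,r\}$, and let $\mv{E}_l$ be the spectral projection for the eigenvalues assigned to $l$. Then $\sum_l\mv{E}_l=\mv{I}$. We have $(\mv{N}-l\mv{I})\mv{F}_l\approx\mv{0}$, and the eigenvalues not assigned to $l$ are at distance at least $\frac12$ from $l$. Hence $(\mv{I}-\mv{E}_l)\mv{F}_l\approx\mv{0}$. This implies $\mv{E}_l\mv{F}_l\approx\mv{F}_l$, and $\mv{E}_l\mv{F}_{l'}\approx\mv{0}$ for $l'\ne l$ in the group. Since $\sum_{l'}\mv{F}_{l'}\approx\mv{I}$, we conclude that $\mv{E}_l\approx\mv{F}_l$. The $\mv{E}_l$'s thus form strategies whose loss tends to zero.

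\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:gap}}\label{app:main}

Fix the unicast or the common case, and fix class (a) or (b). Suppose that the true inequalities $R^*<t$, with $t$ rational, can be enumerated for this class. We can then compute, for each instance, a sequence of upper bounds that converges to $R^*$.

This property passes to $\Theta$ by Theorem \ref{thm:second}, then to $\Psi$ by (\ref{eq:net}), and then to $\Lambda$ by Proposition \ref{prop:perturb}. Indeed, in each step the new quantity is approximated by a maximum of finitely many increasing affine functions of values of the old one. The coefficients and the error bound are computable, and the error bound can be made arbitrarily small. Substituting upper bounds and adding the error bound gives upper bounds whose infimum is the new quantity.

Given a Turing machine, apply Theorem \ref{thm:mip} and Proposition \ref{prop:game}. The result is an instance of (P4) with $\Lambda=p$ if the machine halts and $\Lambda<p$ otherwise. An upper bound below $p$ is therefore eventually produced if and only if the machine does not halt. The set of non-halting machines would then be recursively enumerable, which is false. This proves the stronger statement of Theorem \ref{thm:main}. The first statement follows, since an approximation algorithm would enumerate the true inequalities $R^*<t$.

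For the corollary, replace each channel matrix of an instance by a block-diagonal matrix with $L$ copies of it, and replace $P$ by $LP$. One use of the new system is the same as $L$ uses of the old one. The new instance thus has $LM$ antennas and value $LR^*$. An algorithm with error $e(\cdot)$ would give $R^*$ to within $e(LM)/L$, which is computable and tends to zero. This contradicts Theorem \ref{thm:main}.

Finally, consider the common case, and let $C_k=\log|\mv{I}+\mv{H}_k\mv{S}\mv{H}_k^H|$. Every achievable triple satisfies
\begin{align}\label{eq:cutset}
R_0\le C_3,\qquad R_0+R_1\le\min(C_1,C_2),\qquad Q\le\tr(\mv{G}\mv{S}\mv{G}^H)
\end{align}
for some $\mv{S}\succeq0$ with $\tr(\mv{S})\le P$. Maximizing the objective of (P1) under (\ref{eq:cutset}) is a finite-dimensional convex problem. In (\ref{eq:superposition}), take $N=1$ and $\mv{x}\sim\mathcal{CN}(\mv{0},\mv{S})$, and let $W$ be a copy of $\mv{y}_3$ with independent noise. Then
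\[
I(W;\mv{y}_3)=2C_3-\log|\mv{I}+2\mv{H}_3\mv{S}\mv{H}_3^H|\ge C_3-M\log2,\qquad I(\mv{x};\mv{y}_k|W)\ge C_k-C_3.
\]
By sending a part of $m_1$ together with $m_0$, we achieve all rates with $R_0<I(W;\mv{y}_3)$ and $R_0+R_1<\min_{k=1,2}\min\{C_k,\,I(W;\mv{y}_3)+I(\mv{x};\mv{y}_k|W)\}$. Compared with (\ref{eq:cutset}), each of $R_0$ and $R_0+R_1$ loses at most $M\log2$, while $Q$ is unchanged. Hence $R^*$ lies in an interval of length $2M\log2$ nats, i.e., $2M$ bits, whose endpoints are computable. This proves the corollary.

\end{document}
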